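\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bo}{\mathtt{0}}
\newcommand{\bi}{\mathtt{1}}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\title[Weakly Noetherian algebras with unsolvable word problem]{Finitely presented weakly Noetherian algebras and groups with unsolvable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field we construct a finitely presented associative algebra that satisfies the ascending chain condition on two-sided ideals and has an unsolvable word problem. Its nonzero ideals are principal and form a single descending sequence. We also determine which linear orders occur as the ideal lattice of a finitely presented algebra over a computable field. The construction yields a finitely presented semigroup with the maximal condition on congruences and a finitely presented group with the maximal condition on normal subgroups, both with unsolvable word problem.
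\end{abstract}

\maketitle

\section{Introduction}

A finite presentation need not allow one to decide whether two words are equal. Examples are due to Markov and Post for semigroups, to Novikov for groups and to Bokut for Lie algebras; see the surveys \cite{KS,Miller}. One therefore looks for finiteness conditions that guarantee an algorithm.

A finite Gr\"obner basis is one such condition \cite{Bergman}. Ivanov-Pogodaev \cite{IP} and Ivanov-Pogodaev and Malev \cite{IPM} showed its limits: answering questions of Latyshev, they proved that it does not suffice for recognizing zero divisors or nilpotent elements.

\medskip

In commutative algebra, finite Gr\"obner bases come from Hilbert's basis theorem. An algebra is called \emph{weakly Noetherian} if its two-sided ideals satisfy the ascending chain condition. For a finitely presented algebra this says that every quotient is finitely presented as well. The corresponding property of a group is the maximal condition on normal subgroups, max-$n$.

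In the classical cases this condition goes together with a solvable word problem. This is so for finitely generated commutative algebras, for group rings of polycyclic groups \cite{BCM}, and for finitely generated metabelian groups, which satisfy max-$n$ by a theorem of Hall \cite{Hall}. By Kuznetsov's argument it is also so for all finitely presented simple algebras and groups (see \cite{KS,Miller}). Chain conditions in recursive and recursively presented structures were studied by Baur \cite{Baur} and Kasymov \cite{Kasymov}. To our knowledge, it has not been known whether a finitely presented weakly Noetherian algebra, or a finitely presented group with max-$n$, must have a solvable word problem.

\medskip

We show that the answer is negative in both cases. Theorem \ref{main} gives a finitely presented algebra $A$ with unsolvable word problem whose ideals are exactly
\[
A=I_1\supsetneq I_2\supsetneq I_3\supsetneq\cdots\quad\text{and}\quad 0 .
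\]
No smaller chain would do. Indeed, if an element $c$ generates a least nonzero ideal, then $x\ne0$ is equivalent to the enumerable condition $c\in(x)$, and so the word problem is solvable. The example is a case of Theorem \ref{chains}, which realizes every enumerable chain. Theorem \ref{group} gives the group. These results concern two-sided ideals; the question for left or right Noetherian algebras is not settled here.

\medskip

Several ideas are borrowed. As in \cite{IPM}, a step of a Turing machine is performed by multiplying by a letter. Deriving an enumerable set of relations from finitely many goes back to Higman \cite{Higman} and, for semigroups, to Murskii \cite{Murskii}. Relations of the form $UwV=w'$ are a standard way of producing simple objects; compare \cite{BH}. The unsolvable set we use is Dekker's deficiency set \cite{Dekker}. To our knowledge, self-referential presentations and mapping tori of Steinberg groups both occur in OpenAI's work on the Boone--Higman problem (see \cite{OpenAI}), which concerns simple groups and solvable word problems. No result of that work is used below.

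\section{The plan of construction}

Algebras are associative and unital, $\K$ is a field, and ideals are two-sided. Graphical equality of words is written $\equiv$, and ``enumerable'' means recursively enumerable.

An \emph{enumerable chain} is an enumerable reflexive and transitive relation $\preceq$ on $\N=\{0,1,\dots\}$ such that any two numbers are comparable, $0\preceq k\preceq1$ for all $k$, and $1\not\preceq0$. Fix one. We want words $E_k$ such that every element of the algebra generates the same ideal as some $E_k$, and such that $(E_k)\subseteq(E_n)$ exactly when $k\preceq n$.

This is achieved by an infinite family of \emph{separating relations}. Each of them extracts one word from a linear combination and replaces it by a prescribed word. A Turing machine lists these relations, and finitely many \emph{machine relations} force every listed relation to hold. The separating relations have to deal with all words, including those that contain letters of the machine itself. The machine must therefore know its own description, which we arrange by Kleene's recursion theorem. We then exhibit an infinite Gr\"obner basis, which shows that nothing else collapses.

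\subsection*{Letters.}
The machine has a finite alphabet $T$, and the letter $L$ marks the left end of its tape. The letters $t_{yz}$, where $y,z\in T$, carry out its steps. The letters $P_1,P_2$ decode the two sides of a relation written on the tape. The letters $J_1,J_2,s,q$ produce any number of steps followed by a decoding. Seven more letters form the \emph{blocks}
\[
E_k\equiv b\,a^k\,\bar b\quad(k\ge0),\qquad
U_j\equiv u\,a^j\,\bar u,\qquad V_j\equiv v\,a^j\,\bar v\quad(j\ge1).
\]
Two occurrences of blocks in a word either coincide or are disjoint. The whole alphabet is
\[
\Phi=T\cup\{t_{yz}:y,z\in T\}\cup\{L,P_1,P_2,J_1,J_2,s,q\}\cup\{a,b,\bar b,u,\bar u,v,\bar v\}.
\]

\section{An enumerating Turing machine}

Let $W_0,W_1,\dots$ be a standard numbering of the enumerable subsets of $\{\bo,\bi\}^*$.

We describe a machine by its local rule. The alphabet $T$ contains the digits $\bo,\bi$, a blank $\square$, and a set of \emph{head letters}, among them $H_0$ and $H$. A letter of $T$ that is neither a digit nor a head letter is called \emph{idle}. The blank is idle. A function
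\[
f:(T\cup\{L\})\times T\times T\to T
\]
determines words $C_n$ as follows. Put $C_0\equiv LH_0$. If $C_n\equiv Lx_0\cdots x_n$, then
\[
C_{n+1}\equiv Lx'_0\cdots x'_{n+1},\qquad x'_i=f(x_{i-1},x_i,x_{i+1}),
\]
where $x_{-1}=L$ and $x_{n+1}=x_{n+2}=\square$.

\begin{lemma}\label{machine}
From an index $e$ one can compute $T$ and $f$ with the following properties.
\begin{enumerate}
\item[(i)] Every $C_n$ contains exactly one head letter.
\item[(ii)] If this letter is $H$, then $C_n\equiv LHzy$, where $z\in W_e$ and $y$ is a word in idle letters.
\item[(iii)] Every $z\in W_e$ occurs in this way.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Turing machine with cells $0,1,2,\dots$ that starts on a blank tape, never halts, and enumerates $W_e$ using only idle symbols for its work. It keeps a fixed idle symbol in cell $0$. On finding a word $z$, it shifts its working data to the right, writes $z$ in cells $1,\dots,|z|$, and returns to cell $0$. There it passes once through a special state. It then replaces $z$ by idle symbols and continues.

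The head letters are the pairs (state, scanned symbol). Let $H_0$ be the initial pair, and let $H$ consist of the special state and the symbol in cell $0$. The next content of a cell depends only on that cell and its neighbours, which gives $f$. After $n$ steps all cells beyond cell $n$ are blank, so $C_n$ is the configuration at time $n$.
\end{proof}

\section{Defining relations}

For the moment $e$ is arbitrary, and $T,f$ are given by Lemma \ref{machine}. Choose $\ell\ge3$ with $2^\ell\ge(|\Phi|+2)^2$, and choose a surjection
\[
(d_1,d_2):\{\bo,\bi\}^\ell\to(\Phi\cup\{1,0\})^2 .
\]
Here $1$ is the empty word and $0$ is zero. Extend $d_1,d_2$ multiplicatively to binary words whose length is divisible by $\ell$. Such a word $z$ is a \emph{code} of the relation $d_1(z)=d_2(z)$. Every relation between two words, or between a word and zero, has a code. All choices in this section are made by a fixed algorithm.

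The machine relations are the following, for $i=1,2$. We write $t$ for $t_{\square\square}$.
\begin{align}
x\,t_{yz}&=t_{xy}\,f(x,y,z) && x,y,z\in T;\label{r1}\\
L\,t_{yz}&=L\,f(L,y,z) && y,z\in T;\label{r2}\\
J_i\,s&=t\,J_i;\label{r3}\\
J_i\,q&=P_i;\label{r4}\\
y\,P_i&=P_i && y\text{ an idle letter};\label{r5}\\
z\,P_i&=P_i\,d_i(z) && z\in\{\bo,\bi\}^\ell;\label{r6}\\
LH\,P_i&=1;\label{r7}\\
z\,P_i&=0 && z\text{ a bad word};\label{r8}\\
C_0J_2&=C_0J_1.\label{r9}
\end{align}
A word $z$ is \emph{bad} if it satisfies three conditions: it lies in $T^\ell$ or in $LT^m$ for some $0\le m<\ell$; its last letter is not idle; and it is neither $LH$ nor a binary word.

Relations \eqref{r1} and \eqref{r2} perform a step of the machine, and \eqref{r5}--\eqref{r8} decode the tape. Relations \eqref{r3} and \eqref{r4} propagate \eqref{r9} along the computation. To \emph{reduce} a word is to apply relations from left to right.

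\begin{proposition}\label{run}
Using \eqref{r1}--\eqref{r8} we have the following reductions.
\begin{enumerate}
\item[(i)] $C_nt$ reduces to $C_{n+1}$.
\item[(ii)] If $C_n\equiv LHzy$ as in Lemma \ref{machine} and $\ell$ divides $|z|$, then $C_nP_i$ reduces to $d_i(z)$.
\item[(iii)] If $C_n$ does not contain $H$, then $C_nP_i$ reduces to $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Relation \eqref{r1} replaces $x_kt_{x_{k+1}x_{k+2}}$ by $t_{x_kx_{k+1}}x'_{k+1}$ for $k=n,\dots,0$. Then \eqref{r2} supplies $x'_0$.

(ii) Erase $y$ by \eqref{r5}, decode $z$ by \eqref{r6}, and finish with \eqref{r7}.

(iii) Consider a word $XP_iY$, where $X$ is a prefix of $C_n$ containing the head letter. Since $X\not\equiv LH$, one of \eqref{r5}, \eqref{r6}, \eqref{r8} applies at this occurrence of $P_i$. It either gives zero or shortens $X$ without removing the head letter. So we eventually reach zero.
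\end{proof}

Multiply \eqref{r9} on the right by $s^n$. By \eqref{r3} and Proposition \ref{run}(i), the machine relations imply
\begin{equation}\label{r10}
C_nJ_2=C_nJ_1\qquad(n\ge0).
\end{equation}

\subsection*{Separating relations.}
For $w\in\Phi^*$, let the \emph{level} $\lambda(w)$ be a $\preceq$-least element of the finite set
\[
\{1\}\cup\{k:E_k\text{ is a subword of }w\}.
\]
The condition $\lambda(w')\preceq\lambda(w)$ does not depend on the choice of least elements, and it is enumerable. List all pairs satisfying it as a computable sequence $(w_j,w'_j)$, $j\ge1$, in which every pair occurs infinitely often. By inserting pairs of empty words we arrange that $|w_j|,|w'_j|<j$.

The separating relations are defined by induction on $j$. Call a word $w$ \emph{$j$-reduced} if $|w|<j$ and $w$ contains no left-hand side of \eqref{r1}--\eqref{r8}, of \eqref{r10}, or of a separating relation of index less than $j$. The separating relations of index $j$ are
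\begin{equation}\label{sep}
U_j\,w\,V_j=\begin{cases}w'_j&\text{if }w\equiv w_j,\\ 0&\text{otherwise,}\end{cases}
\qquad\text{for all $j$-reduced }w .
\end{equation}
Since $|C_n|=n+2$, this finite set can be computed from $e$ and $j$, whatever the set $W_e$ may be.

\subsection*{The choice of the machine.}
Choose one code for each relation \eqref{sep}. These codes form a set $W_{h(e)}$, where $h$ is a total computable function. By the recursion theorem there is an index $e$ with $W_e=W_{h(e)}$. \emph{From now on $e$ is this index.} Thus $W_e$ consists of codes of the separating relations built from $e$ itself.

Let $B$ be the $\K$-algebra with generators $\Phi$ and the finitely many relations \eqref{r1}--\eqref{r9}. Put
\[
A=B/(E_0).
\]
Let $S$ be the monoid with zero defined by \eqref{r1}--\eqref{r9} and $E_0=0$. It does not depend on $\K$, and its nonzero elements form a basis of $A$.

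\section{Ideals and enumerable chains}

Call a nonempty set $\Delta\subseteq\N$ a \emph{segment} if $k\preceq n\in\Delta$ implies $k\in\Delta$. This section is devoted to the following result.

\begin{theorem}\label{chains}
For every enumerable chain, the map $I\mapsto\{k:E_k\in I\}$ is an isomorphism from the lattice of ideals of the finitely presented algebra $A$ onto the lattice of segments. The principal ideals of $A$ are the ideals $(E_k)$, and $(E_k)\subseteq(E_n)$ if and only if $k\preceq n$.
\end{theorem}

Over a computable field no other chains occur. Indeed, suppose that the ideals of a nonzero finitely presented algebra are linearly ordered. List its elements effectively as $c_0=0,\ c_1=1,\ c_2,\dots$. Then the relation $c_k\in(c_n)$ is an enumerable chain whose segments correspond to the ideals.

\begin{proposition}\label{derive}
The separating relations hold in $B$.
\end{proposition}

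\begin{proof}
Multiplying \eqref{r10} by $q$ gives $C_nP_2=C_nP_1$. Let $z\in W_e$ be the code of a separating relation. By Lemma \ref{machine} some $C_n$ has the form $LHzy$, and Proposition \ref{run}(ii) gives $d_1(z)=d_2(z)$.
\end{proof}

Let $\mathcal R$ be the system consisting of \eqref{r1}--\eqref{r8}, \eqref{r10} and \eqref{sep}. It contains \eqref{r9} and all its relations hold in $B$, so it is a presentation of $B$. A word is \emph{normal} if it contains no left-hand side of $\mathcal R$.

\begin{proposition}\label{basis}
The system $\mathcal R$ is a Gr\"obner basis. The normal words form a linear basis of $B$, and the normal form of a word is computable.
\end{proposition}

\begin{proof}
We apply the diamond lemma \cite{Bergman}.

\emph{The order.} Give the letters $t_{yz}$ and $s$ weight $2$, and all other letters weight $1$. Compare words first by weight and then lexicographically, taking the $t_{yz}$ as the smallest letters and $J_1<J_2$. This is a well order compatible with multiplication. Relations \eqref{r1}, \eqref{r3} and \eqref{r10} preserve weight and decrease the word lexicographically. Every other relation gives zero or decreases the weight. For \eqref{r6} this uses $\ell\ge3$, and for \eqref{sep} it uses $|w'_j|<j$.

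\emph{Separating relations have no ambiguities.} Let $X\equiv U_jwV_j$ be a left-hand side of \eqref{sep}. The left-hand sides of \eqref{r1}--\eqref{r8} and \eqref{r10} contain no letters of blocks. If one of them met $X$, it would lie in $w$, which is impossible because $w$ is $j$-reduced.

Now suppose that $X$ meets an occurrence of a left-hand side $X'\equiv U_iw'V_i$. We may assume $i\le j$. If $X'$ meets the initial block $U_j$ of $X$, then it contains that block, because $X'$ begins and ends with blocks. The word $w'$ is too short to contain $U_j$. Hence $i=j$, and $X$ and $X'$ start at the same place. Both end at the first subsequent occurrence of $V_j$, so they coincide. The same argument applies if $X'$ meets the final block of $X$. In the remaining case $X'$ lies in $w$. Then $i<j$, and $w$ is not $j$-reduced, a contradiction.

\emph{The other ambiguities.} Apart from $J_is$ and $J_iq$, each remaining left-hand side is a word in $T\cup\{L\}$ followed by one of the letters $t_{yz}$, $P_i$, $J_2$. None of these words is a suffix of another. For \eqref{r5}--\eqref{r8} this follows from the definition of a bad word, and for \eqref{r10} from the fact that $L$ occurs only at the beginning of $C_n$. Therefore the only ambiguities are $C_nJ_2s$ and $C_nJ_2q$.

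The word $C_nJ_2s$ reduces in one step to $C_nJ_1s$ or to $C_ntJ_2$. Both of these reduce to $C_{n+1}J_1$, by Proposition \ref{run}(i), \eqref{r3} and \eqref{r10}.

The two reductions of $C_nJ_2q$ lead to $C_nP_1$ and $C_nP_2$. If $C_n$ does not contain $H$, both reduce to zero. Otherwise they reduce to $d_1(z)$ and $d_2(z)$ for some $z\in W_e$. By the choice of $e$, the relation $d_1(z)=d_2(z)$ belongs to \eqref{sep}. So all ambiguities are resolvable.

Finally, the relations of $\mathcal R$ whose left-hand sides have a given length form a finite computable set. Hence reduction is effective.
\end{proof}

\begin{lemma}\label{level}
If a word $X$ reduces to a word $Y$, then $\lambda(Y)\preceq\lambda(X)$.
\end{lemma}

\begin{proof}
It suffices to consider one step. Take an occurrence of $E_k$ in $X$. If it is disjoint from the left-hand side being replaced, it survives in $Y$. Otherwise the relation is $U_jw_jV_j=w'_j$ and the occurrence lies in $w_j$. In that case $\lambda(Y)\preceq\lambda(w'_j)\preceq\lambda(w_j)\preceq k$. Thus $\lambda(Y)\preceq k$ in both cases. Also $\lambda(Y)\preceq1$, and the lemma follows.
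\end{proof}

\begin{lemma}\label{extract}
Let $\Omega$ be a finite set of normal words, let $w\in\Omega$, and let $\lambda(w')\preceq\lambda(w)$. Then there is $j$ such that $U_jwV_j=w'$ in $B$ and $U_jxV_j=0$ for all $x\in\Omega\setminus\{w\}$.
\end{lemma}

\begin{proof}
Choose $j$ greater than the lengths of all words in $\Omega$ and such that $(w_j,w'_j)=(w,w')$. The words of $\Omega$ are then $j$-reduced, and \eqref{sep} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chains}]
For a segment $\Delta$, let $B_\Delta$ be the span of the normal words whose levels lie in $\Delta$. Multiplying a word by a letter does not raise its level, and neither does reduction, by Lemma \ref{level}. So $B_\Delta$ is an ideal. The word $E_k$ is normal, and it belongs to $B_\Delta$ exactly when $k\in\Delta$.

Conversely, let $I$ be a nonzero ideal of $B$. Suppose that a normal word $w$ occurs with nonzero coefficient in some element of $I$. Applying Lemma \ref{extract} to the support of that element, we see that $I$ contains every word of level $\preceq\lambda(w)$. Hence $I=B_\Delta$, where $\Delta$ is the smallest segment containing the levels of all such $w$.

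It follows that a nonzero element of $B$ generates the ideal $(E_k)$, where $k$ is the greatest level in its support. Also $(E_0)$ corresponds to the least segment, so it is contained in every $B_\Delta$. Passing to $A=B/(E_0)$ proves the theorem.
\end{proof}

\begin{corollary}\label{cong}
Every congruence on $S$ is a Rees congruence. The congruence lattice of $S$ is isomorphic to the lattice of segments.
\end{corollary}

\begin{proof}
Suppose that a congruence identifies a normal word $w$ with a different normal word. Lemma \ref{extract} with $w'\equiv w$ shows that it identifies $w$ with zero. The same lemma shows that every word of level $\preceq\lambda(w)$ is then identified with zero too. Conversely, each segment gives an ideal of $S$ by Lemma \ref{level}.
\end{proof}

\section{The word problem in a weakly Noetherian algebra}

\begin{theorem}\label{main}
For every enumerable Turing degree $\mathbf d$ there is a finitely presented monoid with zero $S$ whose contracted semigroup algebra $A$, over any field $\K$, has the following properties.
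\begin{enumerate}
\item[(i)] $A$ is finitely presented. Its nonzero ideals are principal and form a sequence $A=I_1\supsetneq I_2\supsetneq\cdots$. In particular, $A$ is weakly Noetherian.
\item[(ii)] Both the equality of two words in $A$ and the equality of a word to zero are problems of degree $\mathbf d$. For $\mathbf d\ne\mathbf0$ they are unsolvable.
\item[(iii)] If $\K$ is computable, every proper quotient of $A$ has a solvable word problem.
\end{enumerate}
\end{theorem}

We only need a suitable chain. Choose an injective computable function $g:\{1,2,\dots\}\to\N$ with $g(1)=0$ whose range has degree $\mathbf d$. Following Dekker \cite{Dekker}, put
\[
D=\{0\}\cup\{k\ge1: g(m)<g(k)\text{ for some }m>k\}.
\]
Define $k\preceq n$ to mean that either $k\in D$, or $n\notin D$ and $k\ge n$.

\begin{proposition}\label{dekker}
The set $D$ has degree $\mathbf d$ and infinite complement. The relation $\preceq$ is an enumerable chain.
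\end{proposition}

\begin{proof}
For every $n$, the number $k>n$ with the least value of $g(k)$ is not in $D$. So the complement of $D$ is infinite. Given $x$ and an oracle for $D$, find $k\notin D$ with $g(k)>x$. Then $x$ is in the range of $g$ if and only if it is among $g(1),\dots,g(k)$. Conversely, with an oracle for the range we can check whether all its elements below $g(k)$ have appeared before step $k$. This decides whether $k\in D$.

The relation $\preceq$ places all of $D$ at the bottom and orders the remaining numbers in reverse. We have $0\in D$ and $1\notin D$, so it remains to prove enumerability. The set $D$ is enumerable, and we claim that $k\preceq n$ holds if and only if $k\in D$ or
\begin{equation}\label{test}
k\ge n\ge1\quad\text{and}\quad g(m)>g(n)\text{ whenever }n<m\le k .
\end{equation}
If $n\notin D$ and $k\ge n$, then \eqref{test} holds. Conversely, assume \eqref{test}. If $n\notin D$, then $k\preceq n$. If $n\in D$, then $g(m)<g(n)\le g(k)$ for some $m>k$. Hence $k\in D$, and again $k\preceq n$.
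\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{chains} to this chain. Its segments are $D$, which corresponds to the zero ideal, and the sets $D\cup\{k,k+1,\dots\}$ for $k\notin D$, which correspond to the ideals $(E_k)$. This proves (i).

We have $E_k=0$ in $A$ if and only if $k\in D$. More generally, let $\Delta$ be a segment other than $\N$. The corresponding quotient of $A$ has as a basis the normal words that contain no $E_k$ with $k\in\Delta$. By Proposition \ref{basis}, we can compute in this quotient using an oracle for $\Delta$. Taking $\Delta=D$ gives (ii). All other segments are cofinite, which gives (iii).
\end{proof}

Theorem \ref{chains} also determines the complexity of the chain condition itself.

\begin{corollary}
Over a computable field, the set of finite presentations of weakly Noetherian algebras is $\Pi^1_1$-complete.
\end{corollary}

\begin{proof}
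The condition says that in every sequence of elements some term lies in the ideal generated by the preceding ones. So it is $\Pi^1_1$. Given a recursive linear order on $\{2,3,\dots\}$, reverse it and add a least element $0$ and a greatest element $1$. The construction of $A$ is effective, including the use of the recursion theorem. The resulting algebra is weakly Noetherian exactly when the given order is a well order, and this property of recursive orders is $\Pi^1_1$-complete.
\end{proof}

\section{A ring and an endomorphism for the group question}

From now on $\K=\F_2$, and $A$ is the algebra of Theorem \ref{main} with $\mathbf d\ne\mathbf0$. The last two sections prove the following result.

\begin{theorem}\label{group}
There is a finitely presented group that satisfies the maximal condition on normal subgroups and has an unsolvable word problem.
\end{theorem}

We use elementary matrices over an extension of $A$. The extension is chosen to permit an Eilenberg swindle, of the kind used in \cite{BDH}. We need three known facts.

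\begin{enumerate}
\item[(a)] The Leavitt algebra
\[
\mathcal L=\F_2\langle \xi_0,\xi_1,\eta_0,\eta_1\mid \eta_i\xi_j=\delta_{ij},\ \xi_0\eta_0+\xi_1\eta_1=1\rangle
\]
is simple and has centre $\F_2$ \cite{Leavitt,AC}.
\item[(b)] Thompson's group $F$ is finitely presented. It acts transitively on the dyadic rationals in $(0,1)$ and on their increasing pairs. A point stabilizer is isomorphic to $F\times F$ \cite{CFP}.
\item[(c)] If $R$ is a finitely presented unital ring and $n\ge4$, then the Steinberg group $\St_n(R)$ is finitely presented \cite{KM}.
\end{enumerate}

Recall that $\St_n(R)$ is generated by symbols $x_{ij}(r)$, where $i\ne j$ and $r\in R$. They are additive in $r$ and satisfy $[x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')$ for $i\ne k$, and $[x_{ij}(r),x_{kl}(r')]=1$ for $j\ne k$, $i\ne l$. Here $[g,h]=ghg^{-1}h^{-1}$. This group maps onto the group $\EL_n(R)$ generated by the elementary matrices $e_{ij}(r)$.

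\begin{lemma}\label{ring}
There are a finitely presented simple algebra $\mathcal C$ with centre $\F_2$ and an injective unital endomorphism $\psi$ of $\mathcal C$ whose image commutes with a unital copy of $\mathcal L$ in $\mathcal C$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the tensor product of copies $\mathcal L_\omega$ of $\mathcal L$, indexed by the dyadic rationals $\omega\in(0,1)$. It is central simple by (a). The group $F$ permutes the factors. Let $\mathcal C=\mathcal M\rtimes F$ be the skew group algebra.

To present $\mathcal C$, take presentations of $\mathcal L_{1/2}$ and of $F$. Require $\mathcal L_{1/2}$ to commute with the stabilizer of $1/2$, and also with its own conjugate under one element taking $1/2$ to $3/4$. By (b), finitely many relations express these requirements. They imply that the conjugates $\mathcal L_\omega$ are well defined and commute pairwise. So they present $\mathcal C$. This is the usual argument for wreath products \cite{Cornulier}.

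Suppose that $\sum_g m_gg$ commutes with $\mathcal M$. Then $x\,m_g=m_g\,g(x)$ for all $x\in\mathcal M$. If $m_g\ne0$, then $\mathcal Mm_g=m_g\mathcal M$ is a nonzero ideal. Hence $m_g$ is invertible and $g$ acts as an inner automorphism. An inner automorphism fixes all but finitely many factors, whereas every $g\ne1$ moves infinitely many. Therefore the centralizer of $\mathcal M$ in $\mathcal C$ is $\F_2$.

In a nonzero ideal of $\mathcal C$, choose a nonzero element $\sum m_gg$ with the fewest terms. Since $\mathcal M$ is simple, we may assume $m_1=1$. The commutators of this element with elements of $\mathcal M$ have fewer terms, so they vanish. The element therefore equals $1$, and $\mathcal C$ is simple.

Finally, rescaling $[0,1]$ to $[0,1/2]$ maps $\mathcal L_\omega$ to $\mathcal L_{\omega/2}$ and embeds $F$ as the subgroup supported on $[0,1/2]$. This defines $\psi$. Its image commutes with $\mathcal L_{3/4}$.
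\end{proof}

Put $R=A\otimes_{\F_2}\mathcal C$. It is a finitely presented ring. Extend $\psi$ to $R$ by the identity on $A$, and let $\xi_i,\eta_i$ now denote the generators of the copy of $\mathcal L$ that commutes with $\psi(R)$.

Since $\mathcal C$ is central simple, the ideals of $R$ are the $I\otimes\mathcal C$, where $I$ is an ideal of $A$. If the $c_i$ are linearly independent, the element $\sum a_i\otimes c_i$ generates $I\otimes\mathcal C$ with $I$ generated by the $a_i$. Consequently $r$ and $\psi(r)$ always generate the same ideal.

Set $\alpha_i=\xi_1^{i-1}\xi_0$ and $\beta_i=\eta_0\eta_1^{i-1}$ for $1\le i\le6$, and set $\alpha_7=\xi_1^6$, $\beta_7=\eta_1^6$. Then $\beta_i\alpha_j=\delta_{ij}$ and $\sum\alpha_i\beta_i=1$. Hence
\[
\chi:M_7(R)\to R,\qquad \chi\bigl((r_{ij})\bigr)=\psi\Bigl(\sum_{i,j}\alpha_ir_{ij}\beta_j\Bigr)
\]
is an injective unital homomorphism. On the perfect group $G=\EL_7(R)$ define homomorphisms
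\[
\theta(g)=\diag(\chi(g),1,1,\dots,1),\qquad \theta'(g)=\diag(1,\chi(g),1,\dots,1).
\]
Their images commute. Write $\theta\cdot\theta'$ for their pointwise product. Let $I(g)$ be the ideal of $R$ generated by the entries of $g-1$. By the preceding paragraph,
\begin{equation}\label{samelevel}
I(\theta(g))=(\chi(g)-1)=I(g).
\end{equation}

\begin{lemma}\label{swindle}
The homomorphisms $\theta$, $\theta'$ and $\theta\cdot\theta'$ take values in $\EL_6(R)\subseteq G$. They are conjugate to one another by elements of $\EL_6(R)$.
\end{lemma}

\begin{proof}
By Whitehead's lemma, $\diag(X,X^{-1})\in\EL_{2m}(R)$ for every invertible $m\times m$ matrix $X$. For units $x,y$ of $R$ we have
\[
\diag([x,y],1)=\diag(x,x^{-1})\,\diag(y,y^{-1})\,\diag((yx)^{-1},yx).
\]
Since $G$ is perfect, it follows that $\theta(G)\subseteq\EL_2(R)$. In characteristic $2$ permutation matrices are products of elementary matrices, and a transposition conjugates $\theta$ to $\theta'$. Next take
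\[
X=\begin{pmatrix}\xi_0&\xi_1&0\\0&0&\eta_0\\0&0&\eta_1\end{pmatrix},\qquad
X^{-1}=\begin{pmatrix}\eta_0&0&0\\ \eta_1&0&0\\0&\xi_0&\xi_1\end{pmatrix}.
\]
If $x$ commutes with the $\xi_i$ and $\eta_i$, then $X\diag(x,x,1)X^{-1}=\diag(x,1,1)$. So $\diag(X,X^{-1})\in\EL_6(R)$ conjugates $\theta\cdot\theta'$ to $\theta$.
\end{proof}

\section{Normal subgroups and the word problem}

Let $G_\infty$ be the direct limit of the injective maps
\[
G\xrightarrow{\ \theta\ }G\xrightarrow{\ \theta\ }G\xrightarrow{\ \theta\ }\cdots .
\]
The endomorphism $\theta$ induces an automorphism of $G_\infty$. Let $\Gamma=G_\infty\rtimes\Z$ be the corresponding semidirect product.

\begin{proposition}\label{fp}
The group $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
Let $\pi:\St_7(R)\to G$ be the natural map. Let $Q$ be the subgroup generated by the $x_{ij}(r)$ with $i,j\le6$, and put $Z=Q\cap\ker\pi$.

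The subgroup $Z$ is central, by the argument of \cite[\S5]{Milnor}. Namely, $Q$ normalizes the abelian subgroup generated by the $x_{i7}(r)$, and $\pi$ is injective on that subgroup. Hence $Z$ centralizes it. The same holds for the $x_{7i}(r)$, and these two subgroups generate $\St_7(R)$. Thus $Q$ is a central extension of $\EL_6(R)$ by $Z$.

Consider the maps induced from $H_2(G,\Z)$ to $H_2(\EL_6(R),\Z)$. Since $H_1(G,\Z)=0$, the K\"unneth formula gives $(\theta\cdot\theta')_*=\theta_*+\theta'_*$. By Lemma \ref{swindle} these three maps are equal. Therefore $\theta_*=0$.

The pullback of our central extension along $\theta$ has a class in
\[
H^2(G,Z)=\operatorname{Hom}(H_2(G,\Z),Z).
\]
This class factors through $\theta_*$, so it is zero. Hence there is a homomorphism $\tilde\theta:G\to\St_7(R)$ with $\pi\tilde\theta=\theta$.

By (c), the mapping torus
\[
\bigl\langle \St_7(R),\tau\ \big|\ \tau x\tau^{-1}=\tilde\theta\pi(x),\ x\in\St_7(R)\bigr\rangle
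\]
is finitely presented, since it is enough to let $x$ run over a finite generating set. This group is the semidirect product of $\Z$ with the direct limit of $\St_7(R)$ under $\tilde\theta\pi$. The maps $\pi$ and $\tilde\theta$ identify that limit with the direct limit of $G$ under $\pi\tilde\theta=\theta$, compatibly with the action of $\Z$. So the mapping torus is $\Gamma$.
\end{proof}

By \eqref{samelevel}, the ideal $I(g)$ is well defined for $g\in G_\infty$.

\begin{proposition}\label{normal}
Let $N$ be a normal subgroup of $G_\infty$, and put $I_N=\sum_{g\in N}I(g)$. Then $N=\{h\in G_\infty: I(h)\subseteq I_N\}$.
\end{proposition}

\begin{proof}
Suppose that $I(h)\subseteq I_N$. The ideal $I(h)$ is finitely generated, so it lies in the sum of the ideals of finitely many elements of $N$. These elements and $h$ belong to one term of the direct system. Identify the next term with $G$. In it the elements take the form $\theta(g_1),\dots,\theta(g_m)$ and $h=\theta(g_0)$, where
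\[
I(g_0)\subseteq I(g_1)+\dots+I(g_m).
\]

Put $N_0=N\cap G$ and $J=\{r\in R:e_{12}(r)\in N_0\}$. Conjugating by permutation matrices shows that $e_{ij}(r)\in N_0$ if and only if $r\in J$. The commutator relations between elementary matrices then show that $J$ is an ideal.

For a unit $x$ and the matrix $d=\diag(x,1,\dots,1)$ we have
\begin{equation}\label{comm}
[d,e_{1j}(r)]=e_{1j}((x-1)r),\qquad [d,e_{j1}(r)]=e_{j1}(r(x^{-1}-1)),
\end{equation}
and $d$ commutes with the other elementary matrices. Taking $d=\theta(g_i)$ gives $\chi(g_i)-1\in J$ for $1\le i\le m$. By \eqref{samelevel}, also $\chi(g_0)-1\in J$.

Now take $d=\theta(g_0)$ in \eqref{comm}. We see that $\theta(g_0)$ is central in $G/N_0$. By Lemma \ref{swindle}, the elements $\theta(g_0)$, $\theta'(g_0)$ and $\theta(g_0)\theta'(g_0)$ are conjugate, so they have the same image in $G/N_0$. This image equals its own square and is therefore trivial. Hence $h\in N$. The opposite inclusion is clear.
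\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
The group $\Gamma$ is finitely presented by Proposition \ref{fp}. The ideals of $R$ satisfy the ascending chain condition because those of $A$ do. By Proposition \ref{normal}, $G_\infty$ satisfies max-$n$. In an ascending chain of normal subgroups of $\Gamma$, the intersections with $G_\infty$ and the images in $\Z$ both stabilize. Hence the chain itself stabilizes.

Fix words in the generators of $\Gamma$ that represent the finitely many elements $e_{ij}(x\otimes1)$, $x\in\Phi$, of the first copy of $G$. Using $[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')$, we can compute from $k$ a word representing $e_{12}(E_k\otimes1)$. Since $G$ embeds in $\Gamma$, this word is trivial if and only if $E_k=0$ in $A$, that is, if and only if $k\in D$. The set $D$ is not recursive, so the word problem in $\Gamma$ is unsolvable.
\end{proof}

\begin{rem*}
Adding generators for $0$ and $1$ turns the presentation of $S$ into a finite semigroup presentation. By Corollary \ref{cong} and Theorem \ref{main}, we obtain a finitely presented semigroup with unsolvable word problem whose nontrivial congruences form a single descending sequence. Each of its proper quotients is finitely presented and has a solvable word problem.
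\end{rem*}

\begin{thebibliography}{99}

\bibitem{AC} G. Aranda Pino, K. Crow, \emph{The center of a Leavitt path algebra}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{BCM} G. Baumslag, F. B. Cannonito, C. F. Miller III, \emph{Computable algebra and group embeddings}, J. Algebra 69 (1981).

\bibitem{BDH} G. Baumslag, E. Dyer, A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980).

\bibitem{Baur} W. Baur, \emph{Rekursive Algebren mit Kettenbedingungen}, Z. Math. Logik Grundlagen Math. 20 (1974).

\bibitem{Bergman} G. M. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. 29 (1978).

\bibitem{BH} W. W. Boone, G. Higman, \emph{An algebraic characterization of groups with soluble word problem}, J. Austral. Math. Soc. 18 (1974).

\bibitem{CFP} J. W. Cannon, W. J. Floyd, W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

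\bibitem{Cornulier} Y. de Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, Geom. Dedicata 122 (2006).

\bibitem{Dekker} J. C. E. Dekker, \emph{A theorem on hypersimple sets}, Proc. Amer. Math. Soc. 5 (1954).

\bibitem{Hall} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954).

\bibitem{Higman} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem{IP} I. A. Ivanov-Pogodaev, \emph{Finite Gr\"obner basis algebra with unsolvable problem of zero divisors}, Fundam. Prikl. Mat. 12:8 (2006), 79--96.

\bibitem{IPM} I. Ivanov-Pogodaev, S. Malev, \emph{Finite Gr\"obner basis algebras with unsolvable nilpotency problem and zero divisors problem}, J. Algebra 508 (2018), 575--588.

\bibitem{Kasymov} N. Kh. Kasymov, \emph{Positive algebras with Noetherian congruence lattices}, Siberian Math. J. 33 (1992).

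\bibitem{KS} O. G. Kharlampovich, M. V. Sapir, \emph{Algorithmic problems in varieties}, Internat. J. Algebra Comput. 5 (1995).

\bibitem{KM} S. Krsti\'c, J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).

\bibitem{Leavitt} W. G. Leavitt, \emph{The module type of homomorphic images}, Duke Math. J. 32 (1965).

\bibitem{Miller} C. F. Miller III, \emph{Decision problems for groups: survey and reflections}, in: Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992.

\bibitem{Milnor} J. Milnor, \emph{Introduction to Algebraic $K$-Theory}, Princeton University Press, 1971.

\bibitem{Murskii} V. L. Murskii, \emph{Isomorphic embeddability of semigroups with an enumerable set of defining relations into finitely presented semigroups}, Mat. Zametki 1 (1967).

\bibitem{OpenAI} OpenAI, \emph{Simple $F_\infty$ overgroups of groups with decidable word problem}, preprint, 2026, github.com/openai/math.

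\end{thebibliography}

\end{document}
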